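\documentclass[reqno,12pt]{amsart}
\usepackage[left=2cm,right=2cm,top=1.5cm,bottom=2cm]{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bx}[1]{\langle #1\rangle}

\begin{document}

\title{Partitioning dense sets of $1$-factors into $1$-factorisations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ be a large even integer and let $\F$ be a set of $1$-factors of $K_n$
that omits at most a proportion $n^{-C}$ of all $1$-factors, where $C$ is an
absolute constant. We show that $\F$ can be partitioned into $1$-factorisations
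if and only if all edges of $K_n$ lie in the same number of members of $\F$.
It follows that every sufficiently sparse collection of pairwise disjoint
$1$-factorisations can be completed to a partition of the set of all
$1$-factors. In particular such partitions exist, which answers a question of
Cameron for all large $n$. We also obtain an extension theorem for simple
$1$-factorisations of complete multigraphs.
\end{abstract}

\maketitle

\section{Main results}\label{main}

Let $n=2h$, and let $K_n$ be the complete graph on $\{1,\dots,n\}$. Denote by
$\M$ the set of its \emph{$1$-factors} (perfect matchings), and put
$N=|\M|=(n-1)!!$. A \emph{$1$-factorisation} of a graph is a set of $1$-factors
that partition its edges. We say that a set $T\subseteq\M$ is
\begin{itemize}
\item \emph{decomposable} if it is a disjoint union of $1$-factorisations of
$K_n$;
\item \emph{balanced} if all edges of $K_n$ lie in the same number of members
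of $T$.
\end{itemize}
Decomposable sets are balanced. Our main result gives the converse for all
sufficiently dense sets.

\begin{thm}\label{t1}
There are absolute constants $C$ and $n_0$ with the following property. Let
$n\ge n_0$ be even, and let $\F\subseteq\M$ satisfy $|\F|\ge(1-n^{-C})N$. Then
$\F$ is decomposable if and only if it is balanced.
\end{thm}

A partition of $\M$ into $1$-factorisations is called a \emph{large set}. It has
$(n-3)!!$ members. The question of when large sets exist goes back to Cameron
\cite{Cam}; see \cite{MeRo} for background on $1$-factorisations. There is none
for $n=6$, where any two $1$-factorisations have a common factor. We know of no
published result that gives large sets for infinitely many $n$.
Theorem~\ref{t1} gives them with many members prescribed arbitrarily.

\begin{cor}\label{t2}
Let $n\ge n_0$ be even. Every collection of at most $n^{-C}(n-3)!!$ pairwise
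disjoint $1$-factorisations of $K_n$ is contained in a large set. In particular,
$K_n$ has a large set of $1$-factorisations.
\end{cor}

A balanced set in which each edge occurs $\lambda$ times is also known as a
\emph{simple $1$-factorisation of $\lambda K_n$}. The next statement applies
whether or not this set is decomposable.

\begin{cor}\label{t3}
Let $n\ge n_0$ be even, and let $S$ be a simple $1$-factorisation of
$\lambda K_n$, where $\lambda\le n^{-C}(n-3)!!$. Then $S$ is contained in a
simple $1$-factorisation of $\mu K_n$ whenever $\lambda\le\mu\le(n-3)!!$.
\end{cor}

Both corollaries follow by applying Theorem~\ref{t1} to the complement of the
prescribed $1$-factors, which is balanced.

The corresponding partition problem for regular bipartite graphs was introduced
by Brualdi, Chiang and Li \cite{BCL}, and has recently been studied in
\cite{FPY}. Bryant \cite{Bry} constructed large sets of Hamilton decompositions,
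and Keevash \cite{Kee} constructed large sets of designs with fixed block size.
In our problem the objects being partitioned are spanning subgraphs, and the
general existence theorems for designs do not apply to them.

The proof is by absorption. We use exclusive absorbers in the sense of Barber,
K\"uhn, Lo and Osthus \cite{BKLO}, and combine them into what Delcourt and
Postle \cite{DP} call an omni-absorber. Networks have been used to combine
absorbers by M\"uyesser and Pokrovskiy \cite{MP}; ours is the standard packing
network of parallel computing \cite{Lei}. Our exchanges of two or three
$1$-factors are analogues of the moves that generate the Birkhoff model
\cite{YOT}.

Section~\ref{boxes} states the results that we quote and introduces subgraphs of
small degree with very many $1$-factorisations. Section~\ref{abs} shows that
every small balanced set has an absorber. Section~\ref{res} builds a random
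reservoir in which every balanced subset can be absorbed. Section~\ref{approx}
decomposes nearly all $1$-factors outside the reservoir, and Section~\ref{cover}
covers the remainder and completes the proof of Theorem~\ref{t1}.

\section{Boxes and companions}\label{boxes}

We take $C$ to be a large even integer, put $\rho=n^{-C/2}$, and assume that $n$
is large in terms of $C$. The notation $a\lesssim b$ means that $a\le n^cb$ for
an absolute constant $c$ that does not depend on $C$. Subgraphs are identified
with the characteristic vectors of their edge sets.

Apart from Dirac's theorem and Chernoff's bound, we quote three results. A graph
on $v$ vertices with density $d$ is \emph{$(\varepsilon,t)$-typical} if every set
$W$ of at most $t$ vertices has $((1\pm\varepsilon)d)^{|W|}v$ common neighbours.

\begin{thm}[Keevash and Staden \cite{KS}]\label{ks}
For each $\alpha>0$ there are $t$, $\varepsilon>0$ and $v_0$ such that every
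$(\varepsilon,t)$-typical $2r$-regular graph on $v\ge v_0$ vertices, with
$r>\alpha v$, can be decomposed into any prescribed list of $r$ two-factors.
\end{thm}

We apply this only to complete graphs with a subgraph of bounded degree removed,
and these are clearly typical.

\begin{thm}[Molloy and Reed \cite{MoRe}]\label{mr}
Consider a $4$-uniform hypergraph of maximum degree at most $\Delta$ in which
any two edges share at most one vertex. Its edges can be partitioned into
$(1+O(\Delta^{-1/4}\log^4\Delta))\Delta$ matchings.
\end{thm}

The third result is the case $x(B)=2\PP(B)$ of the main theorem of \cite{MT}.

\begin{thm}[Moser and Tardos \cite{MT}]\label{mt}
Consider finitely many events, each determined by some of a finite set of
independent random variables. Suppose that for each event $B$ the probabilities
of the events sharing a variable with $B$, including $B$, sum to at most $1/8$.
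Sample the variables, and while some event occurs, resample the variables of one
such event. Then the expected number of resamplings is at most $3\sum_B\PP(B)$.
\end{thm}

A \emph{box} is a $1$-factorable spanning subgraph of $K_n$ that is regular of
degree $2$ or $3$ and has at least $n/5$ components. A \emph{companion} of
$\sigma\in\M$ is a $2$-regular box $R$, edge-disjoint from $\sigma$, such that
$R+\sigma$ is also a box. Put $\eta=3\cdot2^{-n/5}$.

\begin{lem}\label{box}
Let $c$ be a constant.
\begin{enumerate}
\item[(i)] A uniformly random $1$-factorisation of a box contains any given
$1$-factor with probability at most $\eta$.
\item[(ii)] Let $Z\subseteq\M$ with $|Z|\le2^{n/20}$. For any list of at most
$2^{n/20}$ boxes, possibly with repetitions, we may choose a $1$-factorisation
of each entry so that all the factors chosen are distinct and lie outside $Z$.
\item[(iii)] If $\sigma\in\M$ and $U$ is a graph of maximum degree at most $c$,
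then $\sigma$ has a companion that is edge-disjoint from $U$.
\item[(iv)] If $H$ is a regular spanning subgraph of degree at most $c$, then
$K_n-H$ can be partitioned into boxes.
\end{enumerate}
\end{lem}

\begin{proof}
In a random ordered $1$-factorisation the colours may be permuted independently
on each component. So each colour class takes a given value with probability at
most $2^{-n/5}$. This proves (i), and (ii) follows by choosing greedily.

For (iii), greedily choose $\lceil n/5\rceil$ disjoint pairs of edges of
$\sigma$ such that no edge of $U$ joins the two edges of a pair. For each pair,
put the four joining edges into $R$. At least $n/6$ vertices remain, and their
number is even. By Dirac's theorem they carry a Hamilton cycle that avoids $U$
and $\sigma$. Add this cycle to $R$.

For (iv), if $K_n-H$ has odd degree, first remove $R+\sigma$, where $\sigma$ is
a $1$-factor of $K_n-H$ and $R$ is a companion avoiding $H$. By
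Theorem~\ref{ks}, what is left can be decomposed into $2$-factors that each
consist of $\lfloor n/4\rfloor$ even cycles.
\end{proof}

We refer to the choice in part (ii) as \emph{realising} the list. We will also
need to know how far a $1$-factor can be moved while another one is held fixed.

\begin{lem}\label{orbit}
Let $\sigma,\tau\in\M$ be edge-disjoint, and let $\Omega$ be the orbit of $\tau$
under the stabiliser of $\sigma$ in $S_n$. Then $|\Omega|\ge2/\eta$. If
$\sigma+\tau$ has at most five cycles, then $|\Omega|\ge N/(120n^5)$.
\end{lem}

\begin{proof}
The stabiliser of $\sigma$ has order $2^hh!\ge N$. If the cycles of
$\sigma+\tau$ have lengths $2k_1,\dots,2k_c$, then at most $c!\prod_j2k_j$
permutations fix both $\sigma$ and $\tau$. This gives the second bound. In
general $c\le h/2$ and $\prod_j2k_j\le2^h$, so
$|\Omega|\ge h!/\lfloor h/2\rfloor!\ge2/\eta$.
\end{proof}

\section{Absorbers for balanced sets}\label{abs}

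An \emph{absorber} for $T\subseteq\M$ is a set $A\subseteq\M\setminus T$ such
that both $A$ and $A\cup T$ are decomposable. The goal of this section is the
following result.

\begin{prop}\label{absorber}
Let $T,Z\subseteq\M$ each have size at most $2^{n/30}$, and suppose that $T$ is
balanced. Then $T$ has an absorber of size $O(n^2|T|)$ that is disjoint from
$Z$.
\end{prop}

We work in the free abelian group with one generator $\bx B$ for each box $B$. A
\emph{tiling} is a partition of $K_n$ into boxes, regarded as the sum of the
corresponding generators. Write $x\equiv y$ \emph{at cost $c$} if $x-y$ is a
signed sum of at most $c$ tilings. By Lemma~\ref{box}(iv):
\begin{equation}\label{same}
\text{two partitions into boxes of one graph of bounded degree are congruent at
cost $2$.}
\end{equation}

For each $\sigma\in\M$ fix a companion $R_\sigma$, and define
\[
[\sigma]=\bx{R_\sigma+\sigma}-\bx{R_\sigma}.
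\]
If $R$ and $R'$ are edge-disjoint companions of $\sigma$, then
$\bx{R+\sigma}+\bx{R'}\equiv\bx{R'+\sigma}+\bx R$ by \eqref{same}. Any two
companions are both edge-disjoint from a third. Hence $R_\sigma$ may be replaced
by any other companion at cost $O(1)$.

\begin{lem}\label{trade}
If $\{\sigma_1,\dots,\sigma_j\}$ and $\{\tau_1,\dots,\tau_j\}$ are
$1$-factorisations of the same graph $H$, where $j\le3$, then
$\sum[\sigma_i]\equiv\sum[\tau_i]$ at cost $O(1)$. If $H$ is a box, then also
$\sum[\sigma_i]\equiv\bx H$ at cost $O(1)$.
\end{lem}

\begin{proof}
Choose companions $R_i$ of $\sigma_i$ and $R'_i$ of $\tau_i$ that are
edge-disjoint from each other and from $H$. By \eqref{same},
\[
\sum\bx{R_i+\sigma_i}+\sum\bx{R_i'}\equiv\sum\bx{R_i'+\tau_i}+\sum\bx{R_i}.
\]
If $H$ is a box, then similarly
$\sum\bx{R_i+\sigma_i}\equiv\bx H+\sum\bx{R_i}$.
\end{proof}

\begin{lem}\label{linear}
There are group elements $\kappa$ and $\omega(e)$, for $e\in E(K_n)$, such that
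$[\sigma]\equiv\kappa+\sum_{e\in\sigma}\omega(e)$ at cost $O(n)$ for every
$\sigma\in\M$.
\end{lem}

\begin{proof}
All congruences up to and including \eqref{cob} have cost $O(1)$. For distinct
vertices $a,b,c,d$, fix a perfect matching $\alpha$ of the other vertices and put
\[
s(a,b;c,d)=[\alpha+ac+bd]-[\alpha+ad+bc].
\]
Replacing $\alpha$ by an edge-disjoint matching gives a congruent element, by
Lemma~\ref{trade} with $j=2$. Passing through a third matching, we see that
$\alpha$ may be replaced by any matching. Therefore
\begin{equation}\label{sym}
s(a,b;c,d)\equiv-s(b,a;c,d)\equiv-s(a,b;d,c)\equiv s(c,d;a,b).
\end{equation}
Next let $a,b,c,d,x,y$ be distinct, and let $\alpha_1,\alpha_2,\alpha_3$ be
edge-disjoint perfect matchings of the other vertices. Then
\begin{align*}
s(a,b;c,d)&\equiv[\alpha_1+xy+ac+bd]-[\alpha_1+xy+ad+bc],\\
s(b,x;c,d)&\equiv[\alpha_2+ay+bc+xd]-[\alpha_2+ay+bd+xc],\\
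s(x,a;c,d)&\equiv[\alpha_3+by+xc+ad]-[\alpha_3+by+xd+ac].
\end{align*}
The three positive terms and the three negative terms form two
$1$-factorisations of the same cubic graph. So Lemma~\ref{trade} gives
\begin{equation}\label{add}
s(a,b;c,d)+s(b,x;c,d)\equiv s(a,x;c,d).
\end{equation}
By \eqref{sym}, the same additivity holds in the second pair of arguments.

Put $\omega(1x)=0$ for all $x$, put $\omega(23)=0$, and put
$\omega(2x)=s(2,1;x,3)$ for $x\ge4$. Additivity shows that
$s(2,1;y,x)\equiv\omega(2y)-\omega(2x)$ for distinct $x,y\ge3$. For $3\le x<y$
put $\omega(xy)=\omega(2x)+s(x,1;y,2)$. It is immediate from the definition of
$s$ that $s(x,1;y,2)-s(y,1;x,2)\equiv s(2,1;y,x)$. Hence
$\omega(xy)\equiv\omega(2x)+s(x,1;y,2)$ holds for $x>y\ge3$ as well. We claim
that
\begin{equation}\label{cob}
s(a,b;c,d)\equiv\omega(ac)+\omega(bd)-\omega(ad)-\omega(bc)
\end{equation}
for all distinct $a,b,c,d$. Both sides satisfy \eqref{sym} and \eqref{add}, and
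we have just checked \eqref{cob} for the quadruples $(2,1;y,x)$ and $(x,1;y,2)$.
Additivity in the second pair then gives \eqref{cob} whenever $b=1$. By
\eqref{sym} it holds whenever $1\in\{a,b,c,d\}$, and by \eqref{add} it holds in
general.

Thus $[\sigma]-\sum_{e\in\sigma}\omega(e)$ is unchanged, at cost $O(1)$, when
two edges $ad,bc$ of $\sigma$ are replaced by $ac,bd$. Any two $1$-factors are
connected by fewer than $h$ such replacements. The result follows.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{absorber}$]
Suppose that each edge lies in $\lambda$ members of $T$, so that
$|T|=\lambda(n-1)$. Take a tiling and $1$-factorise its boxes, to obtain a
$1$-factorisation $F$ of $K_n$. Lemma~\ref{trade} gives
$\sum_{\sigma\in F}[\sigma]\equiv0$ at cost $O(n)$. By Lemma~\ref{linear},
\[
\sum_{\sigma\in T}[\sigma]\equiv|T|\kappa+\lambda\sum_e\omega(e)
\equiv\lambda\sum_{\sigma\in F}[\sigma]\equiv0
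\]
at cost $O(n|T|)$. For $\sigma\in T$, let $\D_\sigma$ be a partition of
$K_n-\sigma$ into boxes that includes $R_\sigma$. Replacing $R_\sigma$ by
$R_\sigma+\sigma$ turns it into a tiling, so $\D_\sigma\equiv-[\sigma]$ at cost
$1$. Consequently there are sums $\D^+$ and $\D^-$ of $O(n|T|)$ tilings such
that
\[
\D^+=\D^-+\sum_{\sigma\in T}\D_\sigma .
\]
This is an equality of multisets of boxes. Realise this multiset outside
$Z\cup T$, and let $A$ be the set of $1$-factors used. Grouping the boxes as on
the left shows that $A$ is decomposable. Grouping them as on the right, and
adding each $\sigma$ to the realisation of $\D_\sigma$, shows that $A\cup T$ is
decomposable.
\end{proof}

\section{A random reservoir}\label{res}

We now construct a set $X$ of density about $\rho$, together with a set that
absorbs all balanced subsets of $X$. Let $\Gamma$ be the pointwise stabiliser of
$\{1,2,3\}$ in $S_n$. For $T\subseteq\M$ put
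$\partial T=\sum_{\sigma\in T}\sigma$, and write $x\sim y$ if $x-y$ is a
constant vector. So $T$ is balanced exactly when $\partial T\sim0$.

For distinct $a,b\ne1$ let $\theta(a,b)=1a+1b-ab$, and define
\[
\delta_{ab}=\theta(2,3)-\theta(a,b),\qquad
\delta_{1a}=\sum_{x\ne1}1x-(h-1)\theta(2,3).
\]
Direct calculation gives
\begin{equation}\label{delta}
\sum_{e\in\sigma}\delta_e=\sigma\ \text{ for all }\sigma\in\M,\qquad
g\delta_e=\delta_{ge}\ \text{ for all }g\in\Gamma.
\end{equation}
Summing over a $1$-factorisation shows that $\sum_e\delta_e\sim0$.

\begin{lem}\label{tokens}
There are pairwise disjoint nonempty sets $P_e^+,P_e^-\subseteq\M$, for
$e\in E(K_n)$, each of size $O(n^2)$, such that $\partial P_e^\pm\sim\pm\delta_e$.
\end{lem}

\begin{proof}
The vector $\theta(x,y)-\theta(x,z)=1y+xz-1z-xy$ is a difference of two
$1$-factors. So $\delta_{ab}$ is a signed sum of at most four $1$-factors, and by
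\eqref{delta} each $\delta_{1a}$ is a signed sum of $O(n)$ of them. Represent a
term $-\sigma$ by a partition of $K_n-\sigma$ into boxes. Represent a term
$+\sigma$ by the box $R_\sigma+\sigma$ together with a partition of
$K_n-R_\sigma$ into boxes. Add one tiling to each list, so that none is empty,
and realise all the lists simultaneously.
\end{proof}

Put $\xi=\lceil\rho N\rceil$ and $\ell=\lceil\log_2\xi\rceil\le n^2$. A
\emph{position} is a pair $(i,j)$ with $0\le i<\xi$ and $0\le j\le\ell$. For
$j<\ell$ there is an \emph{arc} from $(i,j)$ to $(i,j+1)$ and, if $i\ge2^j$,
another to $(i-2^j,j+1)$.

Independently and uniformly, choose $x_0,\dots,x_{\xi-1}\in\M$ and an element
$g_u\in\Gamma$ for each position $u$. Put
\[
P^\pm_{u,e}=g_uP^\pm_{g_u^{-1}e},\qquad
P_u=\bigcup_e\bigl(P^+_{u,e}\cup P^-_{u,e}\bigr).
\]
By \eqref{delta}, $\partial P^\pm_{u,e}\sim\pm\delta_e$. The \emph{links} at $u$
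are the following sets:
\begin{enumerate}
\item[(a)] $P^+_{u,e}\cup P^-_{u,e}$, for each edge $e$;
\item[(b)] $P^+_{u,e}\cup P^-_{u',e}$, for each edge $e$ and each arc from $u$
to $u'$;
\item[(c)] $\{x_i\}\cup\bigcup_{e\in x_i}P^-_{u,e}$, if $u=(i,0)$;
\item[(d)] $\bigcup_eP^+_{u,e}$, if $u=(i,\ell)$.
\end{enumerate}
If the constituents of one of these unions are not disjoint, we omit it. Every
link is then balanced. Let $\LL_u$ be the set of links at $u$.

By Proposition~\ref{absorber}, for each possible value $\LL$ of $\LL_u$ we can
fix pairwise disjoint sets $A_1(\LL),\dots,A_{1/\rho}(\LL)$ of size $\lesssim1$,
each of which is a disjoint union of absorbers, one for each member of $\LL$.
Choose further independent uniform variables $g'_u\in\Gamma$ and
$k_u\in\{1,\dots,1/\rho\}$, and put
\[
A_u=g'_u\,A_{k_u}\bigl((g'_u)^{-1}\LL_u\bigr).
\]
This makes sense because the set of possible values of $\LL_u$ is
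$\Gamma$-invariant. The set $A_u$ is a disjoint union of absorbers for the links
at $u$.

We call the sets $\{x_i\}$, $P_u$ and $A_u$ the \emph{pieces}, and denote them by
$Y_\gamma$. Let $Y$ be their union and let $X=\{x_0,\dots,x_{\xi-1}\}$.

\begin{prop}\label{omni}
Suppose that the pieces are pairwise disjoint. Then $Y\setminus X$ is balanced,
and $(Y\setminus X)\cup L$ is decomposable for every balanced $L\subseteq X$.
\end{prop}

\begin{proof}
The first statement holds because each $P_u$ and each $A_u$ is balanced. Suppose
that each edge lies in $\lambda$ members of $L$. Fix an edge $e$, and let
$i_0<\dots<i_{\lambda-1}$ be the indices with $e\in x_i\in L$. For
$0\le k<\lambda$, the positions
\[
\bigl(k+2^j\lfloor(i_k-k)/2^j\rfloor,\;j\bigr),\qquad 0\le j\le\ell,
\]
form a directed path from $(i_k,0)$ to $(k,\ell)$. Since $i_k-k$ is
nondecreasing in $k$, these $\lambda$ paths are disjoint. Call them the
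$e$-paths.

Take the links of type (c) for all $x_i\in L$, and those of type (d) for all
$i<\lambda$. For each $e$, take the links of type (b) along the $e$-paths, and
those of type (a) at all positions not on an $e$-path. The chosen links
partition $L\cup\bigcup_uP_u$. Each chosen link is decomposable together with its
absorber, and the absorber of each other link is decomposable on its own.
\end{proof}

Two pieces are \emph{neighbours} if they depend on a common variable. In
particular, each piece is a neighbour of itself.

\begin{lem}\label{pieces}
The pieces have the following properties.
\begin{enumerate}
\item[(i)] There are $\lesssim\rho N$ pieces, each of size $\lesssim1$. Each
depends on $O(1)$ variables and has $O(1)$ neighbours.
\item[(ii)] $\PP(\sigma\in Y_\gamma)=\E|Y_\gamma|/N$ for all $\sigma\in\M$ and
all $\gamma$.
\item[(iii)] $\sum_{\gamma'\ne\gamma}\E|Y_\gamma\cap Y_{\gamma'}|\lesssim\rho$
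for all $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is clear, as is (ii) for the pieces $\{x_i\}$. Multiplying all the
$x_i$ and $g_u$ on the left by $g\in\Gamma$ replaces $P_u$ by $gP_u$ and $\LL_u$
by $g\LL_u$. So $P_u$ and $\LL_u$ have $\Gamma$-invariant distributions. Hence
$(g'_u)^{-1}\LL_u$ is independent of $g_u'$, and $A_u$ has a $\Gamma$-invariant
distribution too.

Now $\Gamma$ has four orbits on $\M$: the $1$-factors that contain $12$, those
that contain $13$, those that contain $23$, and the rest. A balanced set
$T$ has exactly $|T|/(n-1)$ members in each of the first three orbits, which have
size $N/(n-1)$. It therefore has density $|T|/N$ in all four orbits. This proves
(ii).

If $Y_\gamma$ and $Y_{\gamma'}$ are not neighbours, then
$\E|Y_\gamma\cap Y_{\gamma'}|\lesssim1/N$ by (ii). If they are distinct
neighbours, then one of them is some $A_u$, and the other does not depend on
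$k_u$. Conditional on all variables except $k_u$, any given $1$-factor lies in
$A_u$ with probability at most $\rho$. So
$\E|Y_\gamma\cap Y_{\gamma'}|\lesssim\rho$, and (iii) follows.
\end{proof}

\section{Approximate partitions}\label{approx}

In this section the pieces have the distribution just described, so they need not
be disjoint. Although $Y$ has density at least of order $\rho$, we show that its
complement can be decomposed with an error of order only $\rho^2$.

\begin{prop}\label{almost}
There is a random decomposable set $D\subseteq\M\setminus Y$ such that
$\E|\M\setminus(Y\cup D)|\lesssim\rho^2N$.
\end{prop}

\begin{proof}
Let $y(\sigma)$ be the number of pieces that contain $\sigma$. By
Lemma~\ref{pieces}, $p=\E y(\sigma)$ does not depend on $\sigma$, and
$p\lesssim\rho$. For $\Phi\subseteq\M$ put
$y(\Phi)=\sum_{\sigma\in\Phi}y(\sigma)$ and $b(\Phi)=\binom{y(\Phi)}2$. Note that
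\begin{equation}\label{bonf}
\text{the indicator of $y(\Phi)=0$ differs from $1-y(\Phi)$ by at most
$b(\Phi)$.}
\end{equation}
Applying this to singletons and using Lemma~\ref{pieces}(iii), we find that
\begin{equation}\label{sizeY}
\E|\M\setminus Y|-(1-p)N\lesssim\rho^2N.
\end{equation}

Fix a tiling $B_1,\dots,B_s$, and let $d_i$ be the degree of $B_i$. Let
$\pi\in S_n$ be uniform and let $\Phi$ be a uniform $1$-factorisation of
$\pi B_i$, both independent of the pieces. By symmetry, Lemma~\ref{box}(i) and
Lemma~\ref{orbit}, for distinct $\sigma,\tau\in\M$ we have
\begin{equation}\label{spread}
\PP(\sigma\in\Phi)=d_i/N,\qquad\PP(\sigma\in\Phi\mid\pi)\le\eta,\qquad
\PP(\tau\in\Phi\mid\sigma\in\Phi)\le\eta.
\end{equation}
We need two estimates. The first is
\begin{equation}\label{second}
\E b(\Phi)\lesssim\rho^2.
\end{equation}
Here $b(\Phi)$ counts pairs of distinct incidences $\sigma\in Y_\gamma$ and
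$\tau\in Y_{\gamma'}$ with $\sigma,\tau\in\Phi$. Pieces that are not neighbours
contribute at most $(3p)^2$ in expectation. Pairs with $\sigma=\tau$ contribute
$\lesssim\rho^2$, by Lemma~\ref{pieces}(iii). The remaining pairs number
$\lesssim\rho N$, and each lies in $\Phi$ with probability at most $3\eta/N$.
This proves \eqref{second}.

The second estimate concerns a fixed function $w\colon\M\to[0,\eta]$ with total
at most $3$. Since each piece has $O(1)$ neighbours,
\begin{equation}\label{var}
\operatorname{Var}\Bigl(\sum_\sigma w(\sigma)y(\sigma)\Bigr)
=O\Bigl(\sum_\gamma\E\,w(Y_\gamma)^2\Bigr)
\lesssim\eta\sum_\gamma\E\,w(Y_\gamma)\lesssim\eta .
\end{equation}

Put $\Delta=\rho^{-20}$, $m_i=\lceil\Delta/(1-d_ip)\rceil\le2\Delta$ and
$t_0=\lceil(1-p)N/(n-1)\rceil$. Choose independent uniform permutations
$\pi_1,\dots,\pi_{t_0}$. A \emph{slot} is a pair $(t,i)$ with $t\le t_0$ and
$i\le s$; there are at most $N$ slots. For each slot $(t,i)$, make $m_i$
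independent uniform \emph{draws} from the $1$-factorisations of $\pi_tB_i$. Form
a hypergraph whose vertices are the slots and the members of $\M$. It has an edge
$\{(t,i)\}\cup\Phi$ for each draw $\Phi$ at $(t,i)$ with $y(\Phi)=0$.

For a slot $z$ let $f(z)$ be its degree. For $\sigma\in\M$ let $f(\sigma)$ be the
number of draws $\Phi\ni\sigma$ with $y(\Phi\setminus\{\sigma\})=0$, which is an
upper bound for its degree. We claim that
\begin{equation}\label{deg}
\E\sum_z|f(z)-\Delta|\lesssim\rho^2\Delta N,
\end{equation}
where the sum is over all vertices of the hypergraph.

For a slot $z=(t,i)$, condition on the pieces and on $\pi_t$. Then $f(z)$ is
binomial, with variance $O(\Delta)$. By \eqref{bonf} its mean is
\[
m_i\Bigl(1-\sum_\tau\PP(\tau\in\Phi\mid\pi_t)\,y(\tau)\Bigr),
\]
up to $m_i$ times the conditional expectation of $b(\Phi)$.

For $\sigma\in\M$, condition on the pieces. Then $f(\sigma)=\sum_tc_t$, where the
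$c_t$ are independent. For each $t$ at most one box $\pi_tB_i$ contains $\sigma$,
so \eqref{spread} gives $\E c_t^2\le(1+2\Delta\eta)\E c_t$. Hence the variance of
$f(\sigma)$ is again $O(\Delta)$. Its mean is
\[
\sum_i\frac{t_0m_id_i}N
\Bigl(1-\sum_{\tau\ne\sigma}\PP(\tau\in\Phi\mid\sigma\in\Phi)\,y(\tau)\Bigr),
\]
where $\Phi$ is sampled from $B_i$ in the $i$th summand. The error in that
summand is at most $t_0m_id_i/N$ times the conditional expectation of $b(\Phi)$
given $\sigma\in\Phi$.

By \eqref{second}, the errors involving $b$ have total expectation
$\lesssim\rho^2\Delta N$. By \eqref{spread} and \eqref{var}, we may replace each
$y(\tau)$ by $p$ in the two displayed expressions, with an exponentially small
expected error. The first then becomes $m_i(1-d_ip)=\Delta+O(1)$. Since
$\sum d_i=n-1$, the second becomes
\[
\sum_i\frac{t_0m_id_i}N\bigl(1-(d_i-1)p\bigr)=\Delta\bigl(1+O(p^2)\bigr)+O(1).
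\]
As $\sqrt\Delta\le\rho^2\Delta$, this proves \eqref{deg}.

Next consider pairs of edges that share two vertices. Either they come from the
same slot and share a $1$-factor, or they come from different values of $t$ and
share two $1$-factors. By \eqref{spread}, the expected number of such pairs is
$O(\Delta^2\eta N)$. Delete one edge from each. Then delete at most
$\sum_z|f(z)-\Delta|$ further edges to make the maximum degree at most $\Delta$.
Counting edges by their slots, we see that at least $t_0s\Delta-W$ edges remain,
where $W\ge0$ and $\E W\lesssim\rho^2\Delta N$.

Pad the edges of size $3$ with private new vertices. By Theorem~\ref{mr}, the
edges can be partitioned into at most $(1+\rho^2)\Delta$ matchings. The largest
of these misses at most $W/\Delta+\rho^2N$ slots. For each $t$ such that it
covers all the slots $(t,1),\dots,(t,s)$, the corresponding draws form a
$1$-factorisation of $K_n$. These $1$-factorisations are pairwise disjoint and
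avoid $Y$. Their union $D$ satisfies $(1-p)N-\E|D|\lesssim\rho^2N$, and the result
follows from \eqref{sizeY}.
\end{proof}

\section{Covering the remainder}\label{cover}

We have no control over which $1$-factors are missed in
Proposition~\ref{almost}. So we need to extend an arbitrary $1$-factor to a
$1$-factorisation using only the reservoir, while avoiding an arbitrary set whose
density is slightly smaller than $\rho$. The next lemma provides a suitable
template. Put $m=\lfloor n/10\rfloor$ and $\Lambda=\{0,1\}^m$.

\begin{lem}\label{template}
Let $\sigma_0\in\M$. Then $K_n-\sigma_0$ can be partitioned into spanning
subgraphs $G$, each regular of degree $2d\in\{4,6\}$, with the following
property. There are maps $f_i\colon\Lambda^2\to\M$, for $i\in\mathbb Z_{2d}$,
such that
\begin{enumerate}
\item[(i)] for all $z_0,\dots,z_{2d-1}\in\Lambda$, the $1$-factors
$f_i(z_{i-1},z_i)$ form a $1$-factorisation of $G$;
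\item[(ii)] the $1$-factors $f_i(z,z')$ are distinct for distinct triples
$(i,z,z')$;
\item[(iii)] each graph $\sigma_0+f_i(z,z')$ has at most five cycles.
\end{enumerate}
\end{lem}

\begin{proof}
Label the edges of $\sigma_0$ as $v^+v^-$, where $v$ runs through the vertices
of $K_h$. The \emph{blow-up} of a subgraph of $K_h$ is obtained by replacing each
edge $vw$ by the four edges $v^\pm w^\pm$. Thus $K_n-\sigma_0$ is the blow-up of
$K_h$.

For $d\in\{2,3\}$ let $Q_{d,g}$ be the graph with vertices $a_j,b_j$, for
$j\in\mathbb Z_g$, and edges $a_{j-k}b_j$, for $0\le k<d$. In particular,
$Q_{2,g}$ is a cycle of length $2g$. Choose $g_1,g_2\ge m$ so that $2g_1+2g_2$
equals $h$ if $h$ is even, and $h-3$ if $h$ is odd. If $h$ is odd,
Theorem~\ref{ks} decomposes $K_h$ into copies of
$Q_{2,g_1}\sqcup Q_{2,g_2}\sqcup K_3$. If $h$ is even, it decomposes $K_h$ into
one copy of $Q_{3,g_1}\sqcup Q_{3,g_2}$ and copies of
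$Q_{2,g_1}\sqcup Q_{2,g_2}$. The graphs $G$ are the blow-ups of these parts.

For $0\le k<d$, let $k'$ be the least nonnegative residue of $k+1$ modulo $d$.
Let $R_k$ be the union of the $4$-cycles
\[
(b_j^+,\ a_{j-k}^+,\ b_j^-,\ a_{j-k'}^-),\qquad j\in\mathbb Z_g.
\]
Then $R_0,\dots,R_{d-1}$ form a $2$-factorisation of the blow-up of $Q_{d,g}$.
The union of $\sigma_0$ with any perfect matching of $R_k$ contains a path of
length four from $a_j^+$ to $a^+_{j+k-k'}$, for each $j$. Since
$|k-k'|\in\{1,2\}$, this union has at most two cycles.

An ordered $1$-factorisation of $R_k$ involves one binary choice for each
$4$-cycle. Let an element of $\Lambda$ determine $m$ of these choices, and fix
the others. On the first component of $G$, let $f_{2k}$ and $f_{2k+1}$ be the
$1$-factorisation of $R_k$ determined by $z_{2k}$. On the second component, let
$f_{2k+1}$ and $f_{2k+2}$ be the $1$-factorisation of $R_k$ determined by
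$z_{2k+1}$. If $h$ is odd, use a fixed $1$-factorisation on the blow-up of $K_3$,
where each factor forms a single $6$-cycle with $\sigma_0$.

Now $f_i$ depends only on $z_{i-1}$ and $z_i$, and (i) and (iii) hold. The graphs
$R_k$ that contain $f_i(z,z')$ on the first two components determine $i$, and
then the $1$-factor determines $z$ and $z'$. This gives (ii).
\end{proof}

\begin{prop}\label{extend}
With probability $1-o(1)$, the random set $X$ has the following property. For
every $\sigma\in\M$ and every $Z\subseteq\M$ with $|Z|\le\rho N/n^7$, there is a
$1$-factorisation of $K_n$ that contains $\sigma$ and has all its other factors
in $X\setminus Z$.
\end{prop}

\begin{proof}
Extend $x_0,x_1,\dots$ to an infinite independent sequence, and let $X_0$ be the
set of its first $\nu$ terms, where $\nu$ is an independent Poisson variable of
mean $\xi/2$. Then $X_0\subseteq X$ with probability $1-o(1)$. Moreover, $X_0$
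contains each $1$-factor independently with the same probability
$\rho_0\ge\rho/3$.

Fix a template as in Lemma~\ref{template}. For $\pi\in S_n$ and a part $G$, call
$(z,z')$ \emph{$i$-admissible} if $\pi f_i(z,z')\in X_0$. We use
Lemma~\ref{template}(ii), Chernoff's bound and a union bound over at most
$n!\,n\,4^{m+1}$ events. They show that with probability $1-o(1)$ the following
hold for all $\pi$, $G$, $i$, $z$ and $z''$:
\begin{itemize}
\item there are $(1\pm0.1)\rho_02^m$ elements $z'$ such that $(z,z')$ is
$i$-admissible;
\item there are $(1\pm0.1)\rho_0^22^m$ elements $z'$ such that $(z,z')$ is
$i$-admissible and $(z',z'')$ is $(i+1)$-admissible.
\end{itemize}
Assume that this is so. Call $(z_0,\dots,z_{2d-1})$ \emph{good} if
$(z_{i-1},z_i)$ is $i$-admissible for every $i$. Starting from an $i$-admissible
pair, we may choose the next $2d-3$ coordinates using the first estimate, and the
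last coordinate using the second. So the numbers of good tuples that extend
different $i$-admissible pairs are positive, and differ by a factor of at most
$(11/9)^4$. There are at least $0.9\rho_04^m$ such pairs. Hence each of them
lies in at most a proportion $3/(\rho_04^m)$ of the good tuples.

Given $\sigma$ and $Z$, choose $\pi$ uniformly subject to $\pi\sigma_0=\sigma$.
By Lemma~\ref{template}(iii) and Lemma~\ref{orbit}, each $\pi f_i(z,z')$ lies in
$Z$ with probability at most $120n^5|Z|/N$. There are fewer than $n4^m$
quadruples $(G,i,z,z')$. So for some $\pi$, the number of quadruples with
$\pi f_i(z,z')\in Z$ is at most $120\rho4^m/n<\rho_04^m/3$. For this $\pi$, each
part $G$ has a good tuple none of whose $1$-factors lies in $Z$. These
$1$-factors, together with $\sigma$, form the required $1$-factorisation.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{t1}$]
Suppose that $\F$ is balanced and put $S=\M\setminus\F$, so that
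$|S|\le\rho^2N$. Sample the variables of Section~\ref{res}, and write $X^*$ and
$Y^*$ for the resulting sets $X$ and $Y$. Let $D$ be given by
Proposition~\ref{almost} for this sample.

Starting from the same sample, apply Theorem~\ref{mt} to the events
$Y_\gamma\cap Y_{\gamma'}\ne\emptyset$, for $\gamma\ne\gamma'$, and
$Y_\gamma\cap S\ne\emptyset$. By Lemma~\ref{pieces}, the events that involve a
given piece have total probability $\lesssim\rho$. Each event shares variables
only with events that involve one of $O(1)$ pieces. So the hypothesis of
Theorem~\ref{mt} holds if $C$ is large enough, and the expected number of
resamplings is $\lesssim\rho^2N$. Each resampling changes $O(1)$ pieces. At the
end the pieces are pairwise disjoint subsets of $\F$. From now on $X$ and $Y$
refer to this final configuration.

By Markov's inequality there is an outcome in which $X^*$ has the property in
Proposition~\ref{extend}, and
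\[
|\M\setminus(Y^*\cup D)|+|Y\mathbin{\triangle}Y^*|+|X^*\setminus X|
\lesssim\rho^2N .
\]
Fix such an outcome. Remove from $D$ each of its $1$-factorisations that meets
$Y\cup S$. Since $D$ avoids $Y^*$, this removes $\lesssim\rho^2N$ factors. We are
left with a decomposable set $D'\subseteq\F\setminus Y$ for which
$U=\F\setminus(Y\cup D')$ has size $\lesssim\rho^2N$.

Process the members $\sigma$ of $U$ one at a time. Let $Z$ consist of
$X^*\setminus X$ and all members of $X$ used at earlier steps. Then
$|Z|\lesssim\rho^2N$, so $|Z|\le\rho N/n^7$ if $C$ is large enough.
Proposition~\ref{extend} therefore extends $\sigma$ to a $1$-factorisation whose
other factors are unused members of $X$.

Let $L$ be the set of members of $X$ that are never used. Then $\F$ is the
disjoint union of a decomposable set, the balanced set $Y\setminus X$, and $L$.
Since $\F$ is balanced, so is $L$. By Proposition~\ref{omni},
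$(Y\setminus X)\cup L$ is decomposable, and hence so is $\F$.
\end{proof}

\section{Concluding comments}

Our argument does not give a practical value for $n_0$, so it does not decide
whether $n=6$ is the only even order without a large set. We have also made no
attempt to optimise $C$. It would be interesting to know whether $n^{-C}$ can be
replaced in Theorem~\ref{t1} by a positive constant.

More generally, one may ask whether the $1$-factors of a dense regular graph can
be partitioned into $1$-factorisations whenever all edges lie in equally many of
them. We do not prove this. Our estimates rely on the transitivity of $S_n$ on
$\M$, most obviously in \eqref{spread}, and a substitute for that would be the
first requirement.

\end{document}
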